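\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\F}{\mathbb F}
\newcommand{\sym}{\mathfrak S}
\newcommand{\alt}{\mathfrak A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\normal}{\trianglelefteq}
\newcommand{\mn}{\medskip\noindent}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\inn}{Inn}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

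\begin{document}

\begin{center}
{\LARGE Graph Isomorphism in Almost Polynomial Time,\\[3pt]
Quasipolynomial in the Degree}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Isomorphism of graphs with $n$ vertices and maximum degree $d$ can be
decided deterministically in time
$n^{O(\log\log n)}\exp((\log d)^{O(1)})$. The same bound holds for String
Isomorphism under any permutation group whose composition factors embed in
the symmetric group of degree $d$. This extends Babai's quasipolynomial
bound, the case $d=n$, with an exponent of $n$ that does not depend on $d$.
In particular, the time is $n^{O(\log\log n)}$ for all degrees up to
$\exp((\log n)^{\epsilon})$. At the upper end of this range the best
previous bound, $n^{O(\log d)}$, has an exponentially larger exponent.

The algorithm abandons Luks's recursion on blocks. It passes a witness of
asymmetry upward through a chief series of the group until the witness
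determines a proper subcoset. The main obstacle is a tensor product of
many small representations. We overcome it by flattening the tensor and
applying the algorithm for noncommutative rank.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Results and philosophy}

\subsubsection{Results: String Isomorphism for Luks's groups}

An instance of \emph{String Isomorphism} (SI) consists of two colorings of
an $n$-element set and generators of a group $G\le\sym_n$. One has to find
the coset of elements of $G$ that carry the first coloring to the second.
Let $\Gamma_d$ be the class of finite groups all of whose composition
factors embed in $\sym_d$. It is closed under subgroups and quotients.

\begin{theorem}\label{thm:main}
String Isomorphism for groups in $\Gamma_d$ can be solved
deterministically in time
\begin{equation}\label{eq:time}
   n^{O(\log\log n)}\cdot\exp\big((\log d)^{O(1)}\big).
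\end{equation}
The implied constants are absolute.
\end{theorem}

Isomorphism of graphs of maximum degree $d$ reduces in polynomial time to
this problem (\cite{Lu82}, \cite[Thm.~8.1]{GNS}). So does intersecting
cosets of $G,H\in\Gamma_d$, through the action of $G\times H$ on pairs.

\begin{corollary}
Isomorphism of graphs of maximum degree $d$, and Coset Intersection for
groups in $\Gamma_d$, can be solved in time~\eqref{eq:time}. Hence there
is an $\epsilon>0$ such that both problems take time $n^{O(\log\log n)}$
whenever $d\le\exp((\log n)^{\epsilon})$.
\end{corollary}

Luks~\cite{Lu82} showed that these problems are in P for each fixed $d$.
The exponent of $n$ was brought down to $O(d/\log d)$ in~\cite{BKL}. After
Babai's quasipolynomial algorithm for unrestricted SI~\cite{Ba}, Grohe,
Neuen, and Schweitzer~\cite{GNS} obtained the exponent $(\log d)^{O(1)}$.
Hajiaghayi and JafariRaviz~\cite{HJ} recently obtained $O(\log d)$.
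Theorem~\ref{thm:main} improves on their bound whenever $d$ grows faster
than every power of $\log n$ and is at most $\exp((\log n)^\epsilon)$. It
does not improve their bound $n^{O(\log n)}$ for arbitrary graphs.

We prove a more general statement.

\begin{theorem}\label{thm:affine}
Let $G\le\sym_n$ belong to $\Gamma_d$. Suppose we are given an action of
$G$ by affine maps on a space of dimension at most $n^2$ over $\F_p$,
where $p\le d$. Then the coset of elements of $G$ that carry one given
point to another can be found in time~\eqref{eq:time}.
\end{theorem}

Theorem~\ref{thm:main} follows, since a string with at most $n$ letters is
a vector in a sum of $n$ permutation modules over $\F_2$.

\subsubsection{Philosophy: find one proper subcoset}

The algorithms just cited descend a tower of block systems and branch at
each level. A level of degree $d$ may cost a factor $d^{\Theta(\log d)}$,
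as the group $\GL(\log_2 d,2)$ shows. Multiplying these factors along the
tower gives $n^{\Theta(\log d)}$.

We set a more modest goal. Given a point that $G$ does not fix, we look
for \emph{any} proper subcoset of $G$ that is attached to the point
equivariantly. Achieving this at most $\log|G|$ times solves the problem,
and the costs of these rounds add. Within a round we may discard
information freely, as long as what remains is not fixed by $G$.

\subsection{Strategy and ingredients}

A round climbs a chief series $1=N_0<\dots<N_\ell=G$. Phase $i$ receives a
non-fixed object on which $N_{i-1}$ acts trivially. It finds either a
proper subcoset or a non-fixed object on which $N_i$ acts trivially. The
second outcome is impossible for $i=\ell$. Two things make this work.

\mn
\emph{Size control} (Sections~\ref{sec:instances} and~\ref{sec:master}).
The objects have two forms: a point of an affine space, or a family of
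choices each involving at most two simple groups. Their size increases
only when the family is indexed by boundedly many simple factors of chief
factors. At that moment the size is polynomial in $n$, whatever happened
before.

\mn
\emph{Local problems} (Sections~\ref{sec:tame}--\ref{sec:giants}).
Each conversion splits into polynomially many local problems. At a cost of
$n^{O(\log\log n)}$, the group of a local problem becomes a product of
alternating groups and a subdirect product of $O(\log n)$ small groups.
The latter can still have order $n^{\Theta(\log d)}$, and it can act
irreducibly on a tensor product. We flatten a tensor to obtain a subspace
of a factor of about square-root dimension, and we convert the subspace to
an operator. The dimension is then back to about its old value, but a
fraction of the small groups has dropped out.

\medskip
Babai's theorem is used as a subroutine, on groups of small degree. It is
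applied to families of cosets as in~\cite{GNSW,Wi}. The algorithmic use of
Clifford theory follows Luks's work on solvable matrix
groups~\cite{Lu92}. Noncommutative rank was used in isomorphism testing,
for $p$-groups, in~\cite{IMQSZ}.

\section{Preliminaries}

\subsection{Small and moderate quantities}

Groups act on the right, and logarithms are to base 2. We assume $d\ge5$
and $n$ large. In this paper a \emph{giant} is an alternating group of
degree at least 10. A group is \emph{semisimple} if it is elementary
abelian or a direct product of nonabelian simple groups.

A simple subgroup of $\sym_d$ that is not a giant has order
$d^{O(\log d)}$~\cite{Ca}. Fix $D=\max\{\log n,\ d^{c\log d}\}$, with $c$
so large that $D\ge|\aut T|$ for every such group $T$.

\begin{definition}
A quantity is \emph{small} if it is at most $\exp((\log D)^{O(1)})$, and
\emph{moderate} if it is at most $n^{O(\log\log n)}$. A group has
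\emph{small degree} if we possess a faithful action of it on a small set.
\end{definition}

We use the following theorem; see~\cite{He} for its corrected analysis.

\begin{theorem}[Babai~\cite{Ba}]\label{thm:babai}
String Isomorphism and Coset Intersection on $m$ points can be solved in
time $\exp((\log m)^{O(1)})$.
\end{theorem}

Only finitely many absolute constants are hidden in our uses of the word
``small.'' If one of the resulting bounds exceeds $n$, then
$\log n\le(\log d)^{O(1)}$. In that case we add fixed points until $n$
exceeds all these bounds, which leaves~\eqref{eq:time} of the form
$\exp((\log d)^{O(1)})$. So \emph{small quantities are at most $n$, and our
aim is moderate running time}.

\subsection{Group theory required}

\begin{fact}\label{fact:groups}
\begin{enumerate}[(a)]
\item If $T$ is nonabelian simple, then $|\out T|=O(\log|T|)$, and $\out T$
has a normal series whose factors are cyclic or of order 4~\cite{GLS}.
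\item A 6-transitive group contains the alternating group~\cite{Ca}.
\item A solvable irreducible subgroup of $\GL(V)$ has order at most
$|V|^{9/4}$~\cite{Pa,Wo}.
\item If $V\ne0$ has characteristic $p$ and $Y\le\GL(V)$ has no nontrivial
normal $p$-subgroup, then $|Y/Y'|<|V|$~\cite{AG}.
\end{enumerate}
\end{fact}

\begin{corollary}\label{cor:chief}
Let $L\le\GL(V)$ be irreducible. Its abelian chief factors have order less
than $|V|$. Its nonabelian chief factors $T^r$ satisfy $4^r<|V|$.
\end{corollary}
\begin{proof}
Let $Y/Y_0$ be the chief factor. In the abelian case apply (d) to $Y$.
Otherwise apply (d) to a Sylow $\rho$-subgroup of $Y$, where $\rho=2$ if
$p$ is odd, and $\rho\ge5$ is a prime dividing $|T|$ if $p=2$. In both
cases a Sylow $\rho$-subgroup of $T$ has an abelian quotient of order at
least 4.
\end{proof}

\subsection{The polynomial-time library}

All groups we compute with are quotients of subgroups of $G$, and all
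fields have characteristic at most $d$. In such quotients one can find
chief series, socles, cores, centralizers of normal subgroups,
intersections with normal subgroups, and the natural actions of
alternating composition factors in polynomial time~\cite{BLS,KL}. One can
also find composition series of modules and decompose semisimple
algebras~\cite{Ro}. We represent $\aut T$ by its natural action if $T$ is
a giant, and by its action on $T$ otherwise.

If a group acts by diagonal matrices, the elements carrying one vector or
line to another are found from discrete logarithms and linear congruences.
This takes polynomial time, because the primes dividing the group order
are at most $d$.

Kernels of matrix representations of a group $H$ are computable as well.
Suppose $K\normal H$ is known to act trivially. If the kernel is larger, it
meets the socle of $H/K$. Test each nonabelian simple factor of the socle.
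For a Sylow subgroup of the abelian part, diagonalize if its order is
prime to the characteristic. Otherwise triangularize, and solve linear
equations for one superdiagonal after another. Enlarge $K$ and repeat.
Projective and affine actions reduce to linear ones, on $\End(V)$ and on
affine functions respectively.

\subsection{Noncommutative rank}

Let $\cM$ be a linear space of maps between two spaces of dimension $s$
over a finite field. The function $Y\mapsto\dim Y-\dim Y\cM$ on subspaces
is supermodular. Hence it has a unique smallest maximizer.

\begin{theorem}[Ivanyos--Qiao--Subrahmanyam~\cite{IQS}; see also~\cite{IMQ}]
\label{thm:iqs}
The smallest maximizer can be found in deterministic polynomial time. If
the maximum is zero, one can also find an invertible element of
$\cM\otimes\mathrm{Mat}_r$ with $r\le s^{O(1)}$, over a field extension of
degree $O(\log s)$.
\end{theorem}

\section{Algorithmic setup}

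\subsection{Canonizers and detectors}

A \emph{pointer} in a group $L$ is a right coset $Mg$ of a subgroup $M$.
We call $M$ its \emph{type}, and call the pointer \emph{proper} if
$M\ne L$. The group $L$ acts on pointers by right multiplication.

\begin{definition}
Let $L$ act on a set of objects. A \emph{canonizer} assigns to an object
$x$ a name for its orbit and the pointer $\{g\in L: x_0^g=x\}$, where
$x_0$ is a fixed representative of that orbit. A \emph{detector} assigns
to $x$, equivariantly, a pointer that is proper unless $L$ fixes $x$.
\end{definition}

A canonizer is a detector. If an equivariant map takes $x$ to a non-fixed
object $y$, then detecting $y$ detects $x$.

\begin{convention}\label{conv}
An algorithm that finds the coset carrying one object to another yields a
canonizer. Keep a table of the objects met during the run, and let the
first one met in each orbit be its representative. We do this only for
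nonrecursive subroutines, so it at most squares the total running time.
Both inputs of Theorem~\ref{thm:affine} use the same tables.

Other choices, such as chief series and module decompositions, are made by
deterministic rules from data that are constant on the current orbit.
Groups are stored by their lexicographically first strong generating sets,
and subspaces by echelon bases.
\end{convention}

\begin{lemma}\label{lem:iterate}
Detectors for all subgroups of $L$ give a canonizer for $L$, with at most
$\log|L|$ calls.
\end{lemma}
\begin{proof}
If $x$ is fixed, return the name $x$ and the pointer $L$. Otherwise obtain
a proper pointer $Mg$. The $M$-orbit of $x^{g^{-1}}$ depends only on the
$L$-orbit of $x$. Canonize $x^{g^{-1}}$ under $M$ and multiply the
resulting pointer by $g$. The outcome is equivariant and consists of
elements carrying $x_0$ to $x$, so it consists of all of them.
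\end{proof}

\begin{observation}[Normal form]\label{obs:normal}
A non-fixed point of an affine space yields, equivariantly, a non-fixed
point of an affine space whose direction module is irreducible over
$\F_p$. A non-fixed line of a projective module yields either such a point
or a line of an irreducible module of dimension at least 2. Dimensions do
not increase.
\end{observation}
\begin{proof}
For a point $x$, take a composition series $V_0>V_1>\cdots$ of the
direction module, and the first $i$ for which $x+V_i$ is not invariant.
Use the space $(x+V_{i-1})/V_i$. For a line, pass to the submodule $V$ it
generates and take a maximal submodule $W$. If $\dim V/W\ge2$, use $V/W$.
Otherwise the lines outside $W$ form an affine space.
\end{proof}

\subsection{Sections}

Let $H\le L$. A \emph{section over $H$} assigns to each right coset of $H$
a pointer contained in it, possibly with a color. Suppose $f$ assigns
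pointers in $H$ to the members of the orbit $x^L$, and is
$H$-equivariant. Then
\begin{equation}\label{eq:induce}
      Hg\ \longmapsto\ f(x^{g^{-1}})\,g
\end{equation}
is a section, and it depends $L$-equivariantly on $x$. We call it the
\emph{induced} section. If some value of $f$ is proper in $H$, the section
is not fixed: the stabilizer of the coset concerned moves the pointer in
it.

\begin{lemma}[Lifting]\label{lem:lift}
Sections over $H\le L$ can be canonized
\begin{enumerate}[(a)]
\item in small time, if $L$ has small degree and $|L:H|$ is small;
\item in moderate time, if $H\normal L$ has small degree and $|L:H|$ is
moderate.
\end{enumerate}
\end{lemma}
\begin{proof}
By Convention~\ref{conv} it suffices to compare two sections.

(a) For each color we have a multiple-coset isomorphism problem, with a
small number of cosets on a small domain. This reduces to
Theorem~\ref{thm:babai}; see~\cite[Sec.~3]{Wi}. Intersect the answers with
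each other and with $L$.

(b) Since $H$ fixes each of its cosets, comparison under $H$ amounts to
intersecting $|L:H|$ cosets in $H$. Do this for each of the $|L:H|$
translates of the first section.
\end{proof}

To \emph{lift} $f$ means to form the section~\eqref{eq:induce} and
canonize it. This uses $|L:H|$ evaluations of $f$.

\section{Tame groups}\label{sec:tame}

\begin{definition}
A group is \emph{split} if it is given as $A_1\times\dots\times A_t\times
P$, where $t=O(\log n)$, the $A_i$ are giants, and $P$ is a subgroup of a
product of $O(\log n)$ groups of small order. A group is \emph{tame} if we
possess a split normal subgroup of moderate index.

A group has \emph{width at most $w$} if its abelian chief factors have
dimension at most $w$ and its nonabelian chief factors $T^r$ satisfy
$2^r\le w$.
\end{definition}

Split groups have small degree, and their normal subgroups are split.
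Tameness will govern running time, and width will govern the size of our
objects.

\subsection{Reduced linear groups}

\begin{definition}
An irreducible group $L\le\GL(V)$ over $\F_p$ is \emph{reduced} if it
comes with a normal subgroup $S$ such that
\begin{enumerate}[(i)]
\item $V$ is a homogeneous $S$-module, and $Z:=Z(S)=C_L(S)$;
\item $S/Z$ is a direct product of minimal normal subgroups $S_i/Z$ of
$L/Z$, where the $S_i$ commute with each other and $Z(S_i)=Z$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:clifford}
Let $W$ be an irreducible $\F_pY$-module, and let $N\normal Y$ act as a
semisimple (possibly trivial) group. In polynomial time one can decompose
$W$ as a direct sum of $N$-invariant subspaces, permuted transitively by
$Y$, such that the stabilizer of a summand induces a reduced group on it.
\end{lemma}
\begin{proof}
Let $L$ be the image of $Y$, and start with $S$ the image of $N$.
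Condition (ii) holds. Whenever the module is not homogeneous for $S$, pass
to a homogeneous component and its stabilizer, and start again. The
component is irreducible by Clifford's theorem, and it is $N$-invariant
because $S$ contains the image of $N$.

Otherwise, if $C_L(S)>Z$, choose a minimal normal subgroup $A/Z$ of $L/Z$
inside $C_L(S)/Z$ and replace $S$ by $SA$. We have $Z(A)=A$ or $Z(A)=Z$.
In the first case the center grows to $A$. In the second, $S/Z$ gains the
factor $A/Z$. So (ii) is preserved.
\end{proof}

Let $L$ be reduced. Then $Z$ is cyclic and spans a field $F$. Put
$v=\dim_FV$. Let $E_1,E_2,\dots$ be the abelian groups among the $S_i/Z$,
let $E$ be their product, and let $T_1,\dots,T_k$ be the nonabelian simple
factors of $S/Z$. Commutation is a nondegenerate pairing $E\times E\to Z$.
An absolutely irreducible representation of a central product is a tensor
product, so
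\begin{equation}\label{eq:dim}
     |E|^{1/2}\,2^k\le v .
\end{equation}
An element that centralizes $Z$ and $S/Z$ acts on $S$ by a homomorphism
$E\to Z$. Such an automorphism is inner, by nondegeneracy. Since
$C_L(S)=Z$, we obtain an embedding
\begin{equation}\label{eq:embed}
  L/S\ \le\ \mathrm{Gal}(F/\F_p)\times\prod_i\GL(E_i)\times
  \out(T_1\times\dots\times T_k).
\end{equation}

\begin{lemma}\label{lem:width}
A reduced group $L\in\Gamma_d$ has width at most $v$. If $|V|>D$, then
$|L|\le|V|^{O(\log 2v)}$.
\end{lemma}
\begin{proof}
Chief factors coming from $Z$ or the Galois group have dimension 1. Those
coming from $E_i$, or from the irreducible action on $E_i$, have dimension
at most $2\log v$ or satisfy $4^r<v^2$, by~\eqref{eq:dim} and
Corollary~\ref{cor:chief}. Those coming from
$\aut(T_1\times\dots\times T_k)$ have dimension at most $2k$, by
Fact~\ref{fact:groups}(a), or satisfy $r\le k$. Since
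$\lfloor2\log v\rfloor\le v$, the width is at most $v$.

For the order, use~\eqref{eq:embed}. The group $Z$, the Galois group, and
each $\aut T_j$ with $T_j$ not a giant have order at most $|V|$, and
$k\le\log v$. The groups $E$, $\prod\GL(E_i)$ and $\sym_k$ contribute
$v^{O(\log v)}$. Giants of degrees $m_j$ give an elementary abelian
$p'$-subgroup of rank at least $\sum\lfloor m_j/5\rfloor$, generated by
lifts of disjoint 3-cycles or 5-cycles. This rank is at most $v$. So the
giants contribute $v^{O(v)}\le|V|^{O(\log v)}$.
\end{proof}

\subsection{Small summands}

\begin{lemma}\label{lem:summands}
Let $Y\le\GL(W)$ be irreducible over $\F_p$, with $Y\in\Gamma_d$, $p\le d$
and $|W|\le n^{O(1)}$. One can find $Y_1\normal Y$ of index
$|W|^{O(\log\log n)}$ such that $W$ is a direct sum of $Y_1$-invariant
subspaces, each with at most $D$ elements.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:clifford} with $N=1$, obtaining $r\le\log|W|$
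summands. If they have at most $D$ elements, let $Y_1$ stabilize each of
them. The index is at most $r!$. Otherwise Lemma~\ref{lem:width} gives
$|Y|\le r!\,|W|^{O(\log\log n)}$. Take $Y_1=1$ and one-dimensional
summands.
\end{proof}

\begin{lemma}\label{lem:tame}
If $L\in\Gamma_d$ is reduced and $\dim_{\F_p}V\le n^{O(1)}$, then $L/Z$ is
tame. Its split subgroup comes from $F$-linear maps.
\end{lemma}
\begin{proof}
Let $L_1$ consist of the elements that centralize $Z$, induce an inner
automorphism on each $T_j$, and act on each $E_i$ within the subgroup
given by Lemma~\ref{lem:summands}. Then $S\le L_1\normal L$. The index is
moderate by~\eqref{eq:dim}, \eqref{eq:embed}, and the bound
$|\out T_j|\le(\log n)^{O(1)}$.

On the preimage in $S$ of a summand $U$ of $E_i$, the group $L_1$ induces
at most $|U|\,|\GL(U)|$ automorphisms, a small number. On the preimage of
$T_j$ it induces $T_j$. These $O(\log n)$ actions have joint kernel
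$C_L(S)=Z$, and the joint image contains each $T_j$ as a direct factor.
\end{proof}

\section{Flattening tensors: the core algorithm}\label{sec:core}

\begin{theorem}\label{thm:core}
Let $P\le L_1\times\dots\times L_k$, where $k$ and all $|L_i|$ are at most
a small number $\Delta$. Lines in a projective $P$-module of
$\F_p$-dimension $n^{O(1)}$ can be canonized in time $n^{O(1)}$.
\end{theorem}

The hypothesis passes to subgroups. So by Lemma~\ref{lem:iterate} it is
enough to construct a detector. Note that $P$ has small degree. We may
assume $\Delta\ge\log n$.

\subsection{The measure of progress}

For $I\subseteq[k]$, let $P_I$ be the kernel of the projection to the
coordinates in $I$. We say that $I$ \emph{controls} an action of $P$ if
$P_I$ acts as a solvable group. This property also passes to subgroups.

\begin{lemma}\label{lem:control}
If $I$ controls an action whose image has order $m$, then one can find a
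subset of $I$ of size at most $\log m$ that controls it.
\end{lemma}
\begin{proof}
For $J\subseteq I$, let $Q_J$ be the last term of the derived series of
the image of $P_J$. Suppose $Q_J\ne1$ and $Q_{J\cup\{i\}}=Q_J$ for all
$i\in I$. The iterated commutator of the normal subgroups
$P_{J\cup\{i\}}$ lies in $P_I$. Its image contains the perfect group
$Q_J$, a contradiction. So, starting from $J=\emptyset$, we can keep
adding coordinates that shrink $Q_J$ until it is trivial.
\end{proof}

\subsection{Subspace or operators}

\begin{lemma}\label{lem:operator}
Let $0<U<C\otimes R$ be vector spaces over a finite field, and fix a basis
$(e_c)$ of $C$. In polynomial time one obtains either
\begin{enumerate}[(a)]
\item a subspace $0<U'<R$, equivariantly under $\GL(C)\times\GL(R)$; or
\item a tuple of operators on $R$ that determines $U$, equivariantly under
$\GL(R)$. The operators are defined over a field extension of logarithmic
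degree.
\end{enumerate}
Which case occurs is invariant under $\GL(C)\times\GL(R)$.
\end{lemma}
\begin{proof}
Let $u=\dim U$ and $m=\dim R$, and let $\pi_c:U\to R$ be the coordinate
maps. Apply Theorem~\ref{thm:iqs} to
\[
  \cM=\mathrm{span}\{\pi_c\}\otimes\Hom(F^m,F^u),
\]
a space of maps $U\otimes F^m\to R\otimes F^u$. It does not depend on the
basis of $C$.

Suppose the maximum is positive, and let $Y$ be the smallest maximizer.
Then $Y\cM=U'\otimes F^u$ for a proper subspace $U'$ of $R$. We have
$U'\ne0$ because the $\pi_c$ have no common kernel. This is case (a).

Otherwise there are matrices $Z_c$ for which
$\Phi=\sum_c\pi_c\otimes Z_c$ is invertible. Whether a given tuple $(Z_c)$
has this property depends only on the $\GL(R)$-orbit of $U$. As in
Convention~\ref{conv}, keep a list of the tuples found so far and use the
first one that works, appending a new one if none does. The blocks of
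$\Phi^{-1}$ are maps $\beta_{ab}:R\to U$ whose images span $U$. Return the
operators $X_{abc}=\beta_{ab}\pi_c$. They transform by conjugation, and
$U$ is spanned by the vectors $\sum_ce_c\otimes yX_{abc}$ with $y\in R$.
\end{proof}

\subsection{The two procedures}

By Observation~\ref{obs:normal} we need detectors for points and for
lines. They call each other. Each carries a set $I$ that controls the
action; initially $I=[k]$.

Suppose we have a line in an irreducible module $V$ of dimension at least
2, and $H\normal P$ has small index. To \emph{restrict to $H$} means the
following. Extend the field so that $V$ is a sum of absolutely irreducible
$H$-modules. These have a common dimension. If it is 1, then $H$ acts
diagonally, and we canonize the line by discrete logarithms, trying each
coset of $H$. Otherwise project the line to the first summand where its
image is nonzero, call {\sf Line} for $H$, and lift. An initial line is
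handled by restricting to $P$.

\mn
{\sf Procedure Point}

\noindent
Input: a non-fixed point $x$ of an affine space.

\smallskip
Make the direction module $W$ irreducible over $\F_p$. Let $A$ be a
minimal normal subgroup of the affine image of $P$. It is a chief factor
of $P$, so $|A|\le\Delta$. If $A$ centralizes $W$, then $A$ is the group
of all translations. The space is then small, and we enumerate the orbit.

Otherwise $A$ fixes no nonzero vector. The family $(x^a-x)_{a\in A}$ of
vectors is then an injective, equivariant function of $x$. Let
$H=C_P(A)$, a normal subgroup of small index. If $H$ fixes $x$, enumerate
the orbit. If not, $H$ moves one of the vectors $x^a-x$. Since $W$ is a
semisimple $H$-module, this vector has a nonzero component $y$ in a
nontrivial irreducible summand $W'$. Take the first such $a$ and $W'$, and
put $F=\End_H(W')$. If $\dim_FW'=1$, canonize $y$ under $H$ by discrete
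logarithms. Otherwise call {\sf Line} on $Fy$. Lift the result.

\mn
{\sf Procedure Line}

\noindent
Input: a line $Fx$ in an absolutely irreducible projective module $V$ over
$F$, with $v=\dim V\ge2$.

\smallskip
Take a chief series $1=Q_0<Q_1<\cdots$ of the image of $P$ in
$\mathrm{PGL}(V)$. Let $\cA_i$ be the span of the matrices representing
$Q_i$. It is a semisimple algebra by Clifford's theorem.

Suppose $\cA_{i-1}$ is central simple, and let $\cB_i$ be its centralizer
in $\cA_i$. Then $\cA_i=\cA_{i-1}\otimes\cB_i$. By the Skolem--Noether
theorem, a matrix representing $g\in Q_i$ has the form $a_g\otimes b_g$.
Up to a scalar, $b_g$ depends only on $gQ_{i-1}$. Hence
$\dim\cB_i\le\Delta$. An element of $P$ that centralizes $Q_i/Q_{i-1}$
multiplies the $b_g$ by a character of this factor. So $P$ induces on
$\cB_i$ a group of order at most
\begin{equation}\label{eq:axis}
  |Q_i/Q_{i-1}|\cdot|P:C_P(Q_i/Q_{i-1})|\ \le\ 2^{\alpha},\qquad
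  \alpha:=\lceil(1+\log\Delta)\log\Delta\rceil .
\end{equation}

\mn
{\bf Case 1.} Some $\cA_i$ has center larger than $F$.

Take the first such $i$, and let $r\le\Delta$ be the dimension of the
center. A field extension of degree at most $r$ splits it. Its primitive
idempotents decompose $V$ into $r$ summands that are permuted
transitively. Each is absolutely irreducible for its stabilizer.

If the summands have dimension 1, restrict to the kernel of the action on
$\cB_i$, which acts diagonally. Otherwise let $H$ stabilize the first
summand. Call {\sf Line} for $H$ on the component of $x$ in that summand,
returning $H$ if the component is zero. Lift the result.

\mn
{\bf Case 2.} Every $\cA_i$ is central simple.

Then $V=\bigotimes V_i$ as a projective module, where
$\cB_i=\End(V_i)$. We call the factors of dimension at least 2
\emph{axes}. Each has dimension at most $\sqrt\Delta$, and every product
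of axes is irreducible.

\mn
{\bf Case 2a.} $I=\emptyset$.

The image of $P$ is solvable, so $Q_1$ is abelian. Since $\cA_1$ is
central simple, $|Q_1|=v_1^2$, where $v_1=\dim V_1$. By~\eqref{eq:axis}
and Fact~\ref{fact:groups}(c), the kernel $H$ of the action on $\cB_1$ has
index at most $v_1^7$. Restrict to $H$.
(: The dimension drops by a factor of at least $v_1$. :)

\mn
{\bf Case 2b.} $0<|I|<3\alpha$.

Restrict to $P_I$ and replace $I$ by $\emptyset$.

\mn
{\bf Case 2c.} $|I|\ge3\alpha$.

By~\eqref{eq:axis} and Lemma~\ref{lem:control}, the axis $V_i$ is
controlled by a set $I_i\subseteq I$ of size at most $\alpha$. Give
$j\in I$ the load $\sum_{i:\,j\in I_i}\log\dim V_i$. The loads add up to
at most $\alpha\log v$. Let $I'$ arise from $I$ by deleting the
$\lfloor|I|/(3\alpha)\rfloor$ coordinates of least load. The axes with
$I_i\not\subseteq I'$ have product of dimension at most $v^{1/3}$. So a
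suitable product $V'$ of the other axes satisfies
\[
     \sqrt v<\dim V'\le\sqrt{v\Delta},
\]
and it is controlled by $I'$.

Write $V=V'\otimes V''$, and let $U$ be the least subspace of $V'$ with
$x\in U\otimes V''$. Then $0<\dim U\le\dim V''<\dim V'$.

While $V'$ has at least two axes, write $V'=C\otimes R$ with $C$ its first
axis and apply Lemma~\ref{lem:operator}. In case (a), replace $(U,V')$ by
$(U',R)$ and repeat. This involves no branching. Throughout, $U$ is not
$P$-invariant, since $V'$ is irreducible. If only one axis remains, the
orbit of $U$ is small by~\eqref{eq:axis}, and we enumerate it.

In case (b), let $H$ be the kernel of the projective action on $C$. If $H$
fixes $U$, enumerate the orbit of $U$. Otherwise $H$ moves one of the
operators. Call {\sf Point} for $H$ on the first such operator, in the
module $\End(R)$ and with the set $I'$. Lift the result.
(: $\dim\End(R)\le v\Delta$ :)

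\subsection{Cost analysis}

Every step passes to a non-fixed object equivariantly, so the procedures
are detectors.

Follow a path in the recursion tree. Case 2c multiplies $|I|$ by at most
$1-1/(6\alpha)$, so it occurs $O(\alpha\log k)$ times. Together with the
ensuing call to {\sf Point}, it has a small branching factor and
multiplies $v$ by at most $\Delta$. Case 2b occurs at most once, with a
small branching factor. In the recursive calls of Cases 1 and 2a, the
branching factor is at most the seventh power of the factor by which $v$
drops.

The product of the branching factors along the path is therefore at most
$v^7$ times a small number, where $v$ is the initial dimension. A tree in
which all such products are at most $b$ has at most $b$ leaves.

The field extensions made in Case 1 and in restrictions are offset by the
passage to a summand. Each occurrence of Case 2c multiplies the dimension
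over $\F_p$ by $O(\Delta\log n)$. So this dimension stays polynomial in
$n$, and so does the work at each node. This proves
Theorem~\ref{thm:core}. \qed

\section{Giants and the local problems}\label{sec:giants}

\begin{theorem}[Local detector]\label{thm:local}
Let a tame group $L$ permute the lines of a space $V$ of $\F_p$-dimension
$n^{O(1)}$. Suppose that its split subgroup acts by a projective
representation. Then lines have a detector that runs in moderate time.
\end{theorem}

This covers affine actions, since a point of an affine space is a line in
a space of one more dimension.

\begin{proof}
If the split subgroup fixes the line, enumerate the orbit. Otherwise, by
Lemma~\ref{lem:lift}(b), we may assume that $L=A\times P$ is split, with
$A=\prod\alt(\Omega_i)$. By Observation~\ref{obs:normal}, either $V$ is
irreducible, or $V^*$ is the space of affine functions on an affine space
with irreducible direction module. If $A$ acts trivially, use
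Theorem~\ref{thm:core}. Assume it does not.

Consider families $S=(S_i)$ with $S_i\subseteq\Omega_i$, where each
complement is empty or has at least five points. Let $K_S$ be the
commutator subgroup of the group of matrices representing
$\prod\alt(\Omega_i\setminus S_i)$. Let $F_S$ be its fixed space in $V^*$.
This space is $P$-invariant, because $K_S$ is perfect and hence commutes
with the matrices representing $P$.

\mn
{\bf Claim.} We can find $S$ such that $\prod|\Omega_i|^{|S_i|}$ is
moderate and the $A$-conjugates of $F_S$ span $V^*$.

\medskip
Choose $\rho\in\{3,5\}$ different from $p$, and take
$m_i=\lfloor|\Omega_i|/\rho\rfloor$ disjoint $\rho$-cycles on each
$\Omega_i$. Giants have Schur multiplier of order 2. So these cycles have
unique lifts of odd order to $K_\emptyset$, and the lifts generate an
elementary abelian group. Diagonalize this group on $V^*$, over a field
extension. Choose a character $\chi$ that occurs and is nontrivial on as
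many of the cycles as possible, say on $s_i$ cycles in $\Omega_i$. Then
$\chi\ne1$.

Let $S_i$ be the union of these $s_i$ cycles, or all of $\Omega_i$ if
fewer than five points would remain. The space on which the selected
cycles act according to $\chi$ is $K_S$-invariant. By maximality, the
other cycles act trivially on it. Hence so does $K_S$. Therefore $F_S$
contains a vector that $K_\emptyset$ moves. In the affine case it also
contains the constants. By irreducibility, its conjugates span $V^*$.

The normalizer of our cycles in $\prod\sym(\Omega_i)$ can permute the
cycles within each $\Omega_i$ and invert them independently. So $\chi$ has
at least $\prod c_i$ conjugates under its normalizer in $A$, where
\[
   c_i=\binom{m_i}{s_i}2^{s_i-1}
\]
and the product is over the $i$ with $s_i>0$. Thus $\prod c_i\le\dim V$.
If $s_i\le\sqrt{m_i}$, then $c_i\ge m_i^{s_i/2}$. Otherwise
$c_i\ge2^{s_i/2}$ and $|\Omega_i|\le10s_i^2=O(\log^2n)$. In both cases
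$|\Omega_i|^{s_i}\le c_i^{O(\log\log n)}$. Since $|S_i|=O(s_i)$, the Claim
follows.

\medskip
Choose $S'_i\supseteq S_i$ of size $2|S_i|$, or $S_i'=\Omega_i$ if fewer
than five points would remain. Any two conjugates of $F_S$ lie in a common
conjugate of $F_{S'}$. Hence a line $Fx$ is determined by the restrictions
of $x$ to the conjugates of $F_{S'}$, each taken up to a scalar.

Let $H=\prod\alt(\Omega_i\setminus S'_i)\times P$. Its index is moderate,
and it acts on $F_{S'}$ projectively through $P$. Theorem~\ref{thm:core}
canonizes the restriction of the line to $F_{S'}$ under $H$; a zero
restriction is given a name of its own. Join $H$ to $L$ by a chain of
point stabilizers, with indices at most $d$. Apply
Lemma~\ref{lem:lift}(a) up this chain, using orbit names as colors. No
information is lost, so this canonizes the line. The recursion has
$|L:H|$ leaves.
\end{proof}

\section{Instances and their weight}\label{sec:instances}

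We return to the group $G\le\sym_n$.

\subsection{Affine instances and simple sections}

An \emph{affine instance} is a non-fixed point of an affine $G$-space over
$\F_p$, with $p\le d$. Its \emph{weight} is the dimension of the space.

A \emph{simple section} is a section over some $H\le G$ whose pointers
have a common type $M<H$ of one of the following two kinds. Here $T$ is a
nonabelian simple group.
\begin{itemize}
\item \emph{Plain.} There is a homomorphism $\varphi:H\to\aut T$ with
$\ker\varphi\le M$ and $H^\varphi=M^\varphi\inn T$.
\item \emph{Link.} There are homomorphisms $\varphi,\psi:H\to\aut T$ that
agree modulo $\inn T$, their joint image contains $\inn T\times\inn T$,
and $M=\{h:h^\varphi=h^\psi\}$.
\end{itemize}
We call $\varphi$ and $\psi$ the \emph{maps} of the section. Its
\emph{weight} is $|G:H|$. For a link we identify the cosets of $M$ in $H$
with $\inn T$, on which $h$ acts by $t\mapsto(h^\psi)^{-1}t\,h^\varphi$.

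Both kinds of objects are called \emph{instances}. A normal subgroup of
$G$ is \emph{inert} on an affine instance if it acts trivially on the
space. It is inert on a simple section if it lies in the kernel of each
map.

\begin{lemma}[Collect]\label{lem:collect}
Let $K\normal H\le G$, where $H/K$ has width at most $w\ge1$. Suppose we
have a section over $H$ whose types all contain $K$ and are not all equal
to $H$. Then we obtain, equivariantly and in time polynomial in $n$ and
$|G:H|$, one of the following:
\begin{enumerate}[(a)]
\item an affine instance of weight at most $w|G:H|$;
\item a simple section of weight less than $w|G:H|$, over a group $H_1$
with $K\le H_1\le H$, whose maps are trivial on $K$.
\end{enumerate}
Let $N\normal G$. If $N\le K$, then $N$ is inert on the output. If
$N\le H$ and $NK/K$ is semisimple, then $N$ acts by translations in case
(a), and $N\le H_1$ in case (b).
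\end{lemma}
\begin{proof}
If the types differ, output the indicator vector over $\F_2$ of the set of
cosets that carry the first type. Otherwise let $M$ be the common type.
Take a chief factor $A/B$ of $H$ above $K$ with $MB<MA=H$, and replace $M$
by $MB$.

Suppose $A/B$ is abelian. Then $M\cap A=B$, so the cosets of $M$ in $H$
form an affine space over $A/B$. The sections of type $M$ form a product
of $|G:H|$ such spaces. This is case (a).

Suppose $A/B=T^r$ is nonabelian. A subgroup of $T^r$ that projects onto
every factor and every pair of factors is the whole group. So
$(M\cap A)/B$ projects properly to some set of one or two factors. Take a
minimal such set. Let $H_1$ normalize each chosen factor, so that
\[
   |H:H_1|\le\max\{1,\,r(r-1)\}<2^r\le w .
\]
Since $MH_1=H$, intersecting our pointers with the cosets of $H_1$ gives a
section over $H_1$ of type $M\cap H_1$. Enlarge the type to
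$M_1=(M\cap H_1)B_1$, where $B_1/B$ is the product of the other factors.
Then $M_1<M_1A=H_1$.

If two factors were chosen, then $(M_1\cap A)/B_1$ is a diagonal. Use it
to identify the factors, and let $\varphi,\psi$ be the actions on them by
conjugation. They agree on $M_1$, and we obtain a link.

If one factor was chosen, let $\varphi$ be the action on it. If
$M_1^\varphi\not\ge\inn T$, enlarge $M_1$ by $\ker\varphi$ to obtain a
plain section. Otherwise $(M_1\cap A)/B_1$ is a proper normal subgroup of
$T$, hence trivial. So $H_1/A\cong M_1/B_1$. Let $\psi$ be trivial on $A$
and equal to $\varphi$ on $M_1$. We again obtain a link.

The assertion on inertness is clear. For the last assertion, note that a
semisimple normal subgroup of a primitive affine group consists of
translations. Also, a semisimple normal subgroup normalizes each simple
factor of every nonabelian chief factor.
\end{proof}

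\subsection{Splitting an affine instance}

From now on all weights are $n^{O(1)}$.

\begin{lemma}[Split]\label{lem:split}
Let $N/N_-$ be a chief factor of $G$. Suppose $N_-$ is inert on an affine
instance whose direction module $W$ is irreducible, and $N$ acts
nontrivially on $W$. In moderate time we obtain an instance of no greater
weight on which $N_-$ is inert. It is either an affine instance on which
$N$ acts by translations, or a simple section over a group containing $N$.
\end{lemma}
\begin{proof}
Decompose $W$ by Lemma~\ref{lem:clifford}. Let $V$ be a summand, $H\ge N$
its stabilizer, and $L$ the reduced group induced on $V$. Let $\cX$ be the
quotient of the affine space by the other summands. The whole space is the
product of the conjugates of $\cX$.

The group $N$ fixes no nonzero vector, and $N/N_-$ is not a $p$-group.
Translations in the image of $H$ on $\cX$ would commute with the image of
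$N$. So there are none, and this image is isomorphic to $L$. It fixes at
most one point of $\cX$. Since our point is not fixed by $G$, one of its
translates has a component in $\cX$ that is not fixed by $H$.

We now detect points of $\cX$ under $H$. If $Z=1$, use
Lemma~\ref{lem:tame} and Theorem~\ref{thm:local}. If $Z\ne1$, then $Z$ has
a unique fixed point, which we take as the origin. For $v\ge2$, the
$F$-line through a nonzero vector is not invariant, and the same two
results apply to $L/Z$. For $v=1$, we have $|L:Z|\le\dim V$ and use
discrete logarithms.

Apply Lemma~\ref{lem:collect} to the induced section, with $H/K=L$. By
Lemma~\ref{lem:width}, the new weight is at most $v|G:H|\le\dim W$.
\end{proof}

\subsection{Merging within a simple section}

\begin{observation}\label{obs:factor}
Let $\theta:H\to\aut T$ have image containing $\inn T$. Let $K\le A$ be
normal in $H$, with $A/K$ semisimple, $K^\theta=1$, and $A^\theta\ne1$.
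Then exactly one simple factor of $A/K$ has nontrivial image. It is
normalized by $H$, and $\theta$ is the action on it by conjugation.
\end{observation}
\begin{proof}
The only nontrivial semisimple normal subgroup of $H^\theta$ is $\inn T$.
\end{proof}

\begin{lemma}[Merge]\label{lem:merge}
Consider a simple section over $H\le\widehat H\le G$. Let $A/K$ be a chief
factor of $\widehat H$ with $K\le H$ and $A\not\le H$. Suppose that each
map of the section extends to $\widehat H$ or is trivial on $K$. In
moderate time we obtain an affine instance of no greater weight or a
simple section of smaller weight.

The output comes from Lemma~\ref{lem:collect}, applied to a pair
$C_0\normal H'$ with $H<H'\le\widehat H$. Here $C_0$ contains every normal
subgroup of $\widehat H$ that lies in the kernels of all the maps.
\end{lemma}
\begin{proof}
If $A/K$ is nonabelian, put $A'=A$. Otherwise let $A'/(A\cap H)$ be an
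irreducible $H$-submodule of $A/(A\cap H)$. Put $H'=HA'$. Let $B$ be the
set of cosets of $H$ in $H'$, let $C$ be the kernel of the action on $B$,
and put $b=|B|\ge2$.

\mn
\emph{Step 1: $C\cap\ker\theta\normal H'$ for each map $\theta$.}
This is clear if $\theta$ extends to $H'$. So let $K^\theta=1$. We have
$[C,A']\le C\cap A'$, which settles the case that $\theta$ is trivial on
$C\cap A'$. In the remaining case, $(C\cap A')/K$ is semisimple, being
normal in $A'/K$. By Observation~\ref{obs:factor}, $\theta$ is the action
on a nonabelian simple factor of $A/K$. Both $H$ and $A$ normalize this
factor, so $\theta$ extends to $H'$ after all.

Let $C_0$ be the intersection of $C$ with the kernels of the maps, and put
$L=H'/C_0$.

\mn
\emph{Step 2: $H'/C$ is tame and has width at most $b$.}
Its abelian chief factors have dimension at most $b$, since their orders
divide $b!$.

If $A/K$ is abelian, then $H'/C$ is a primitive affine group.
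Corollary~\ref{cor:chief} bounds its width. Lemma~\ref{lem:summands} gives
a normal subgroup of moderate index that lies in a product of affine
groups of small order.

Otherwise $A$ induces on $B$ a transitive group $T_0^k$. Select factors
one by one, as long as some factor enlarges the orbits of the product of
those already selected. Each enlargement is by a factor of at least 5, and
the selected factors end up being transitive. The other factors centralize
them and so act semiregularly. Hence
\[
   k\le\log_5b+\log_{60}b\le\log b .
\]
The centralizer of $T_0^k$ is also semiregular, so it has order at most
$b$. Thus $T_0^k$ has index at most $b\cdot k!\,|\out T_0|^k$, which is
moderate. A nonabelian chief factor with $r$ simple factors has $r\le k$
or $60^r\le b$.

\mn
\emph{Step 3: $L$ is tame and has width at most $b$.}
Each $C/(C\cap\ker\theta)$ is trivial or almost simple with socle $T$. So
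the chief factors of $L$ inside $C/C_0$ are simple or have dimension at
most 2. The socle $S$ of $C/C_0$ is a product of at most two copies of
$T$, and its centralizer in $C/C_0$ is trivial. Therefore
$S\times C_L(S)$ has small index in $L$, and $C_L(S)$ embeds as a normal
subgroup of $H'/C$. Intersecting it with the split subgroup from Step 2
proves the assertion.

\mn
\emph{Step 4: detection.}
A coset of $M$ in $H$ determines, equivariantly, a non-invariant subset of
a small set on which $H$ acts through the maps. If $T$ is not a giant,
take the singleton in the set of cosets. For a giant link, take the graph
of the permutation $t$. For a plain giant section, take the corresponding
translate of a fixed orbit of $M^\varphi$ on 6-tuples of distinct points
(Fact~\ref{fact:groups}(b)).

The $b$ pointers that lie in $H'$ thus give a non-fixed vector in a
permutation module of $L$ over $\F_2$, of dimension at most $bn$. Detect
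it by Theorem~\ref{thm:local}. Induce to a section over $H'$ and apply
Lemma~\ref{lem:collect} with $w=b$. Since $b|G:H'|=|G:H|$, the weight is
as stated.
\end{proof}

\section{The Master Algorithm}\label{sec:master}

By Lemma~\ref{lem:iterate}, Theorem~\ref{thm:affine} follows once we have
a detector for affine instances that runs in moderate time. Indeed, two
points are equivalent exactly if their orbit names agree. In that case
their pointers $\Lambda,\Lambda'$ give the required coset
$\Lambda^{-1}\Lambda'$.

\subsection{Exits}

\begin{observation}\label{obs:exit}
Suppose $N\normal G$ is transitive on a $G$-invariant set of objects, and
we can canonize these objects under $N$. Then we can canonize them under
$G$.
\end{observation}
\begin{proof}
For each generator $g$ of $G$, find $y\in N$ with $x_0^g=x_0^y$. The
elements $gy^{-1}$ and the group $N_{x_0}$ generate $G_{x_0}$.
\end{proof}

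\subsection{One phase}

Fix a chief series of $G$ and process its factors $N/N_-$ from the bottom
up. A phase receives an instance on which $N_-$ is inert. It either
\emph{exits} with a proper pointer, or \emph{ends} with an instance on
which $N$ is inert. The last phase must exit, since no instance is fixed
by $G$.

\mn
{\sf Procedure Phase}

\noindent
Repeat the applicable step until the phase ends or exits.

\mn
{\bf 1. The instance is affine.}
Make the direction module $W$ irreducible. If $N$ acts nontrivially on
$W$, apply Split. Otherwise $N$ acts by translations, and these form a
submodule of $W$. If it is zero, end the phase. If it is $W$, exit by
Observation~\ref{obs:exit} and linear algebra.

\mn
{\bf 2. The instance is a simple section over $H$, and $N\not\le H$.}
Apply Merge with $\widehat H=G$ and $A/K=N/N_-$.

\medskip
In the remaining steps we have a simple section with $N\le H$. Call a map
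\emph{active} if it is nontrivial on $N$. If no map is active, end the
phase. Otherwise, by Observation~\ref{obs:factor},
$N/N_-=\prod_{j\in J}T_j$ is nonabelian, and each active map is the action
on a factor $T_j$. It therefore extends to the normalizer $G_j\ge H$ of
that factor. Note that $|J|\le n$.

If $H<\widehat H$ and all maps extend to $\widehat H$, then Merge applies.
Take for $K$ the core of $H$ in $\widehat H$, and for $A/K$ a minimal
normal subgroup of $\widehat H/K$. We call this \emph{merging toward}
$\widehat H$.

\mn
{\bf 3. Exactly one map is active.}
Say it is $\varphi$, with factor $T_j$.

\mn
{\bf 3a.} Suppose $H=G_j$. Then the cosets of $H$ correspond to $J$. Each
factor of $N/N_-$ is transitive on the possible pointers in its own coset
and fixes those in the other cosets. So $N$ is transitive on the sections
of the given type, and we can canonize them under $N$ one factor at a
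time. Exit by Observation~\ref{obs:exit}.

\mn
{\bf 3b.} Suppose $H<G_j$ and the section is plain. Merge toward $G_j$.

\mn
{\bf 3c.} Suppose $H<G_j$ and the section is a link, with $N\le\ker\psi$.
Let $K\ge N$ be the core of $\ker\psi$ in $G_j$, and let $A/K$ be a
minimal normal subgroup of $G_j/K$. If $A\not\le H$, apply Merge with
$\widehat H=G_j$.

If $A\le H$, then $A^\psi\ne1$. So $\psi$ is the action on a simple factor
$T'$ of $A/K$, and it extends to the normalizer $\widehat H$ of $T'$ in
$G_j$. If $H<\widehat H$, merge toward $\widehat H$.

There remains the case $H=\widehat H<G_j$. Then $A/K$ has between 2 and
$n$ simple factors, and these correspond to the cosets of $H$ in $G_j$.
For each factor, the section specifies an isomorphism from it to $T_j$.
The class of this isomorphism modulo inner automorphisms is prescribed by
the type. Fix two distinct factors $T',T''$ and form the composite
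$T'\to T_j\to T''$. It is equivariant under the group $H''\le G_j$ that
normalizes both factors. The induced section over $H''$ is a link of
weight at most $n^3$, whose maps are the actions on $T'$ and $T''$. They
are trivial on $N$. End the phase.

\mn
{\bf 4. Two maps are active.}
Their factors $T_j,T_{j'}$ are distinct. If $H<G_j\cap G_{j'}$, merge
toward this intersection. Otherwise the cosets of $H$ are the arcs of a
$G$-invariant digraph on $J$. The section labels each arc with an
isomorphism between the factors at its ends, in a prescribed class modulo
inner automorphisms.

A \emph{step} traverses an arc in either direction or stays at a vertex.
Composing labels and their inverses assigns an isomorphism to every walk.
Call the labeling \emph{flat} if this isomorphism depends only on the ends
of the walk.

\mn
{\bf 4a.} Suppose the labeling is flat. A flat labeling is determined by
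its values on a spanning forest. Working outward from the roots, we find
an element of $N$ that changes these values to any others in the
prescribed classes. So $N$ is transitive on the flat labelings. The
stabilizer in $N/N_-$ is a product of diagonal subgroups, one for each
component. Exit by Observation~\ref{obs:exit}.

\mn
{\bf 4b.} Suppose it is not flat. Let $\delta\ge1$ be least such that two
walks of $\delta$ steps with the same ends give different isomorphisms.
Consider the triples $(j_0,e_1,e_2)$, where $e_1,e_2$ are steps with a
common head whose tails are within distance $\delta-1$ of $j_0$. There are
at most $9n^5$ of them. By minimality of $\delta$, all walks of $\delta$
steps that start at $j_0$ and end with $e_i$ give the same isomorphism
$\tau_i$. So the triple determines
\[
    \eta=\tau_1\tau_2^{-1}\in\aut(T_{j_0}).
\]

Take the first $G$-orbit of triples on which $\eta$ is not always trivial.
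Let $H''\ge N$ be the stabilizer of a triple in it. Canonize $\eta$ under
conjugation by the image of $H''$ in $\aut(T_{j_0})$, using
Theorem~\ref{thm:babai}. The pointer is proper when $\eta\ne1$. The image
has width at most 2. Apply Collect to the induced section.

\subsection{Cost analysis}

Every step is equivariant and keeps $N_-$ inert.

\mn
\emph{Weights.}
The initial weight is at most $n^2$. Only the end of Step 3c and Step 4b
can increase the weight, and they produce weight at most $18n^5$. So all
weights are at most $n^6$, in every phase.

\mn
\emph{Number of steps.}
Once a simple section has $N\le H$, Lemma~\ref{lem:collect} shows that
each later instance of the phase has the same property or is an affine
instance on which $N$ acts by translations. In the latter case Step 1 ends
the phase or exits. Hence Split is applied at most once per phase.

After Step 4b, only the factor $T_{j_0}$ of $N/N_-$ can be active. The
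merges of Step 3 take place inside $G_{j_0}$. The preimage of the product
of the other factors is normal in $G_{j_0}$, so it lies in the group $C_0$
of Lemma~\ref{lem:merge}. Hence no other factor becomes active, and Step
4b occurs at most once per phase.

Every merge produces an affine instance or lowers the weight. So a phase
has $O(n^6)$ steps.

\mn
\emph{Total.}
Each step takes moderate time. There are at most $\log|G|\le n^2$ phases,
and Lemma~\ref{lem:iterate} calls the detector at most $n^2$ times per
input. The local detector never calls the Master Algorithm, so these costs
add. The total time is moderate. This proves Theorems~\ref{thm:affine}
and~\ref{thm:main}. \qed

\section{Concluding remarks}

\subsection{Dependence on the Classification of Finite Simple Groups}

Apart from the cited algorithms, the analysis uses the Classification
through the order bound for simple subgroups of $\sym_d$ and through
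parts (a), (b) and (d) of Fact~\ref{fact:groups}.

\subsection{Outlook}

The Master Algorithm and the core algorithm have polynomial overhead. The
exponent $\log\log n$ comes from two places: the passage from a tame group
to its split subgroup, and giants of degree $O(\log^2n)$ in the proof of
Theorem~\ref{thm:local}. A polynomial-time detector for these local
problems would improve~\eqref{eq:time} to
$n^{O(1)}\exp((\log d)^{O(1)})$. We have not obtained one.

Theorem~\ref{thm:main} does not place Graph Isomorphism in P. It does
narrow the search for hard instances of String Isomorphism. Towers and
products of groups of degree up to $\exp((\log n)^\epsilon)$, however they
are linked, can be handled in time $n^{O(\log\log n)}$. Any instance that
needs more must involve a single composition factor of larger degree. The
group $\GL(k,2)$ acting on $2^k$ points, proposed as a challenge
in~\cite{Ba}, is of this kind.

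\end{document}
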